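\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{problem}{Problem}

\def\Z{{\mathbb{Z}}}
\def\Q{{\mathbb{Q}}}
\def\R{{\mathbb{R}}}
\def\C{{\mathbb{C}}}
\def\G{{\mathbb{G}}}
\def\MA{{\mathbb{A}}}
\def\MB{{\mathbb{B}}}
\def\Qb{{\overline{\mathbb{Q}}}}
\def\A{{\mathcal{A}}}
\def\PP{{\mathcal{P}}}
\def\g{{\mathfrak{g}}}
\def\s{{\mathfrak{s}}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Tr}{\mathrm{Tr}}

\title{Finite sets of primes in $\C(t)$, the independence property, and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
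\maketitle

\begin{abstract}
We prove that the field $\C(t)$ has the independence property. More precisely, the function field of any curve over an algebraically closed field of characteristic zero interprets the Hilbert symbol of $\Q$ on positive square classes, and through it the set of prime numbers with all its finite subsets. As a corollary, no function field, in any characteristic and over any constants, is NIP, $n$-dependent, or $\mathrm{NTP}_2$. This confirms Shelah's conjecture on NIP fields for all function fields.
\end{abstract}

\tableofcontents

\section{Introduction}

How much can be said in the first-order language of the field $\C(t)$? The question belongs to the circle of problems raised by Tarski, Malcev and the Robinsons, and it has been answered for most of the neighbours of this field. Arithmetic can be interpreted in $\R(t)$ \cite{Denef}, in $\C(t_1,t_2)$ \cite{KR}, and in function fields of positive characteristic \cite{ES}. The usual methods rely on quadratic forms, norm forms, or the Frobenius map. None of them applies to $\C(t)$, which has characteristic zero and trivial Brauer group.

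For this reason $\C(t)$ became a test case for conjectures on tame fields. The stable fields conjecture says that an infinite stable field is separably closed, and $\C(t)$ was regarded as a possible counterexample (see \cite{JTWY}). Scanlon \cite{Scanlon} studied a natural source of complexity in this field, the definable set of $j$-invariants of elliptic curves with complex multiplication. He showed that $\C$ with a predicate for this set is stable and decidable. Very recently Dembner and Franklin \cite{DF}, and independently Conant, Freitag, Terry and Ye \cite{CFTY}, proved that $\C(t)$ is unstable, by showing that it has the strict order property.

The strict order property is compatible with a tame theory: $\R$ and $\Q_p$ have it. What these fields lack is the \emph{independence property}, that is, they are NIP. Shelah's conjecture says that an infinite NIP field is separably closed, real closed, or carries a non-trivial henselian valuation (see \cite{HHJ}). It predicts that every function field has the independence property. In positive characteristic this follows from \cite{KSW}. For $\C(t)$ the question has, to our knowledge, remained open.

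We answer it by interpreting finite sets, in the spirit of Kharlampovich, Myasnikov and Sohrabi \cite{KMS}. They interpret in a given structure a superstructure of finite sets, after which weak second order statements become first-order. We show that $\C(t)$, and every function field of a curve over an algebraically closed field of characteristic zero, interprets an infinite set together with all its finite subsets (Theorem \ref{th:main}). This gives at once the independence property, all its higher-arity versions, the tree property of the second kind, and a new proof of the strict order property. With the easier cases added, the independence and tree properties hold in every function field (Theorem \ref{th:all}).

The infinite set is the set of prime numbers, and it is reached as follows. In $\C(t)$ one can say that the Jacobian of a curve of genus $1$ or $2$ maps non-trivially to a given abelian variety; ideas of this kind appear in \cite{Denef,Duret,Scanlon}. To an abelian variety with complex multiplication we attach a totally real number field. We then use certain algebraic families of abelian varieties to measure the degree of a compositum of such fields (Proposition \ref{pr:degree}); this is the main step. Degrees of composita detect whether a biquadratic field lies in a dihedral field, and this is governed by the Hilbert symbol. Finally, the Hilbert symbol defines the primes and their finite sets.

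We interpret finite sets of primes, but not finite binary relations on primes. So we do not prove that $\C(t)$ is rich in the sense of \cite{KMS}, and we do not settle whether its theory is decidable.

\section{Interpretability and finite subsets}

\subsection{Properties inherited under interpretations}

A structure $\MA$ is \emph{interpretable} in $\MB$ if there is a surjection from a definable subset of some $B^m$ onto the universe of $\MA$ under which the preimages of equality and of the graphs of the basic operations and predicates are definable. Parameters are allowed. Interpretability is transitive, and formulas of $\MA$ translate into formulas of $\MB$ (see \cite[Section 2]{KMS}). Fields are considered in the language of rings. We put $[N]=\{1,\ldots,N\}$.

\begin{definition}
A structure $\MA$ has
\begin{itemize}
\item[1)] the property $\mathrm{IP}_n$ if there is a formula $\phi(x;y_1,\ldots,y_n)$ such that for every $N$ there are tuples $b_{r,i}$ ($r\in[n]$, $i\in[N]$) and $a_I$ ($I\subseteq[N]^n$) with
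$$\MA\models\phi(a_I;b_{1,i_1},\ldots,b_{n,i_n})\Longleftrightarrow(i_1,\ldots,i_n)\in I;$$
\item[2)] the property $\mathrm{TP}_2$ if there is a formula $\phi(x;y)$ such that for every $N$ there are tuples $b_{ij}$ ($i,j\in[N]$) for which the sets $\phi(\MA;b_{i1}),\ldots,\phi(\MA;b_{iN})$ are pairwise disjoint for each $i$, while $\bigcap_i\phi(\MA;b_{i,f(i)})\neq\emptyset$ for each $f\colon[N]\to[N]$;
\item[3)] the strict order property if, for some formula $\phi(x;y)$, the sets $\phi(\MA;b)$ form arbitrarily long strictly increasing chains.
\end{itemize}
\end{definition}

Here the variables may be tuples. By compactness these definitions agree with the usual ones. The property $\mathrm{IP}_1$ is the independence property. A structure without $\mathrm{IP}_n$ is called \emph{$n$-dependent}, and one without $\mathrm{TP}_2$ is called $\mathrm{NTP}_2$. Translation of formulas shows that each of the three properties passes from $\MA$ to any structure that interprets $\MA$.

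Let $\PP$ be the set of prime numbers. Denote by $\Fin(\PP)$ the two-sorted structure which consists of $\PP$, the set of all finite subsets of $\PP$, and the membership predicate.

\begin{lemma}\label{le:fin}
A structure that interprets $\Fin(\PP)$ has $\mathrm{IP}_n$ for all $n$, $\mathrm{TP}_2$, and the strict order property.
\end{lemma}
\begin{proof}
It suffices to consider $\Fin(\PP)$ itself. For $\mathrm{IP}_n$ label distinct primes by the elements of $[N]^n$. Let $b_{r,i}$ consist of those whose $r$-th coordinate is $i$, let $a_I$ consist of those with label in $I$, and use the formula $x\cap y_1\cap\ldots\cap y_n\neq\emptyset$. For $\mathrm{TP}_2$ label distinct primes by the functions $f\colon[N]\to[N]$, let $b_{ij}$ consist of those with $f(i)=j$, and use the formula $x\in y$. The same formula has the strict order property.
\end{proof}

\subsection{The Hilbert symbol}

Let $G=\Q_{>0}/\Q_{>0}^2$. We represent elements of $G$ by positive integers. For a prime $p$ let $(a,b)_p=\pm1$ be the Hilbert symbol of $\Q_p$, and put
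$$\Delta(a,b)=\{p\in\PP\mid(a,b)_p=-1\},\qquad G_p=\{c\in G\mid c\in\Q_p^{*2}\}.$$
We use the following facts from \cite[Chapters III and IV]{Serre}. The symbol is a non-degenerate symmetric bimultiplicative form on $\Q_p^*/\Q_p^{*2}$. It is trivial on pairs of units if $p$ is odd. Since $a,b>0$, the product formula says that $\Delta(a,b)$ is finite of even cardinality. For $a\neq1$ it is empty if and only if $b$ is a norm from $\Q(\sqrt a)$. We write $a\perp b$ if $\Delta(a,b)=\emptyset$, and consider the structure
$$\G=\langle G;\ \cdot\ ,\perp\rangle.$$

\begin{lemma}\label{le:approx}
Let $S$ be a finite set of primes and let $e_p\in\Q_p^*/\Q_p^{*2}$ for $p\in S$. There is a positive integer $e=mq$, where $m$ is a product of primes from $S$ and $q\notin S$ is a prime, which lies in the class $e_p$ for each $p\in S$.
\end{lemma}
\begin{proof}
Let $m$ be the product of those $p\in S$ for which $e_p$ has odd valuation. The remaining requirement prescribes an invertible residue class for $q$ modulo $8\prod_{p\in S}p$. Apply Dirichlet's theorem.
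\end{proof}

\begin{prop}\label{pr:hilbert}
The structure $\Fin(\PP)$ is interpretable in $\G$.
\end{prop}
\begin{proof}
Put $U(a,b)=\bigcup_{p\in\Delta(a,b)}G_p$.

\medskip\noindent
{\it Claim 1. Every finite set $\Delta\subset\PP$ of even cardinality has the form $\Delta(a,b)$.}

Choose $a$ which is a non-square at each $p\in\Delta$. Let $S$ consist of $\Delta$ and the primes dividing $2a$. By Lemma \ref{le:approx} there is $b=mq$ such that for $p\in S$ one has $(a,b)_p=-1$ exactly when $p\in\Delta$. The symbol is trivial outside $S\cup\{q\}$, and it is trivial at $q$ by the product formula.

\medskip\noindent
{\it Claim 2. One has $c\notin U(a,b)$ if and only if $\exists e\,(a\perp be\ \wedge\ ac\perp e)$.}

If such an $e$ exists then $(a,b)_p=(a,e)_p=(c,e)_p$ for all $p$, so $c$ is a non-square at each $p\in\Delta(a,b)$. Conversely, let $c\notin U(a,b)$, and let $S\supseteq\Delta(a,b)$ be the set of primes dividing $2abc$. For $p\in\Delta(a,b)$ both $(a,\cdot)_p$ and $(c,\cdot)_p$ are non-trivial characters, so they both equal $-1$ on some class $e_p$. For the other $p\in S$ put $e_p=1$. Take $e=mq$ from Lemma \ref{le:approx}. Then $(a,be)_p=(ac,e)_p=1$ for all $p\neq q$, and hence also for $p=q$.

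\medskip
Thus the sets $U(a,b)$ are uniformly definable. Lemma \ref{le:approx} shows that the subgroups $G_p$ are pairwise incomparable, and that
\begin{equation}\label{eq:member}
p\in\Delta(a,b)\Longleftrightarrow G_p\subseteq U(a,b).
\end{equation}
So $\Delta(a,b)\subseteq\Delta(a',b')$ if and only if $U(a,b)\subseteq U(a',b')$. By Claim 1 the condition $|\Delta(a,b)|=2$ is definable: it says that $U(a,b)$ is minimal among the non-empty sets of this form.

Suppose $\Delta(a,b)=\{p,q\}$ and $c\in U(a,b)$. Consider the set
$$T(a,b,c)=\{x\in G\mid x\in U(a,b),\ xc\in U(a,b)\}.$$
It equals $G_p$ if $c\in G_p\smallsetminus G_q$, and $G_q$ if $c\in G_q\smallsetminus G_p$. If $c\in G_p\cap G_q$ it equals $G_p\cup G_q$, which is not a subgroup. Hence the subgroups among the sets $T(a,b,c)$ are exactly the groups $G_p$, and this interprets $\PP$. By Claim 1 every finite set of primes has the form $\Delta(a,b)\smallsetminus\{p\}$, where $p$ may or may not belong to $\Delta(a,b)$. Membership is definable by (\ref{eq:member}), and therefore so is equality of sets.
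\end{proof}

\section{Abelian varieties and totally real fields}

In this section $\Qb$ is the algebraic closure of $\Q$ in $\C$. Number fields are actual subfields of $\Qb$, not isomorphism classes.

\subsection{Quartic fields}

We call a totally real quartic field \emph{primitive} if it has exactly one quadratic subfield. The primitive fields containing $\sqrt a$, where $1\neq a\in G$, are the fields $\Q(\sqrt\theta)$ with $\theta\in\Q(\sqrt a)$ totally positive and of non-square norm $N(\theta)=\theta\theta'$. Indeed, $\Q(\sqrt a,\sqrt\theta)$ fails to be primitive exactly when $\theta$ is a rational multiple of a square. In that case the norm is a square. Conversely, if $N(\theta)=m^2$ with $m>0$, then $\theta(\theta'+m)^2=m^2(\theta+\theta'+2m)$ is rational.

The next lemma is a form of the classical embedding criterion for the dihedral group of order $8$.

\begin{lemma}\label{le:dihedral}
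Let $a,b\in G\smallsetminus\{1\}$ be distinct. Then $a\perp b$ if and only if there are primitive quartic fields $F_1\ni\sqrt a$ and $F_2\ni\sqrt b$ with $[F_1F_2:\Q]\leq8$.
\end{lemma}
\begin{proof}
Let $b=N(\theta)$, where $\theta=x+y\sqrt a$ and $x>0$. Then $\theta$ is totally positive and $y\neq0$. Let $u,u'$ be the positive square roots of $\theta,\theta'$. The element $(u+u')^2=2x+2\sqrt b$ is totally positive and has norm $4y^2a$. So $F_1=\Q(u)$ and $F_2=\Q(u+u')$ are primitive, and both lie in $F_1(\sqrt b)$.

Conversely, let $F_1=\Q(\sqrt\theta)$ and $F_2=\Q(\sqrt\eta)$ with $\theta\in\Q(\sqrt a)$ and $\eta\in\Q(\sqrt b)$. Put $L=\Q(\sqrt a,\sqrt b)$. Since $\sqrt b\notin F_1$ and $\sqrt a\notin F_2$, the subfields $L(\sqrt\theta)$ and $L(\sqrt\eta)$ of $F_1F_2$ both have degree $8$. Hence they coincide, and $\theta\eta$ is a square in $L$. Taking the norm to $\Q(\sqrt b)$ we see that $N(\theta)$ is a square in $\Q(\sqrt b)$. It is not a square in $\Q$, so $N(\theta)\in b\Q^{*2}$.
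\end{proof}

\subsection{The field of a complex structure}

Let $B$ be a complex abelian variety and $H=H_1(B,\Q)$. The complex structure of $B$ is an operator $J_B\in\End(H)\otimes\R$ with $J_B^2=-1$. The group $\Aut(\C)$ acts on $\End(H)\otimes\C$ through the second factor, and we call the operators $\sigma J_B$ the \emph{conjugates} of $J_B$. Since $J_B$ is real, each conjugate is obtained with $\sigma$ in
$$\Gamma=\Aut(\C/\Q(i)).$$
Note that a $\Gamma$-stable subspace of $\C^m$ is defined over $\Q(i)$, and an $\Aut(\C)$-stable one is defined over $\Q$.

\begin{definition}
The field $F(B)\subseteq\R$ is generated by the matrix entries of $J_B$ in a basis of $H$.
\end{definition}

This field depends only on the isogeny class of $B$. A simple abelian variety $B$ \emph{has CM} if $\End(B)\otimes\Q$ contains a field $M$ of degree $2\dim B$. Then $M$ is a totally imaginary quadratic extension of a totally real field, and $B$ can be defined over $\Qb$ \cite{Shimura}. The next two lemmas restate standard facts about reflex fields in the form that we need.

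\begin{lemma}\label{le:CM}
A simple complex abelian variety $B$ has CM if and only if the conjugates of $J_B$ commute pairwise. In this case they are real, and $F(B)$ is a totally real number field.
\end{lemma}
\begin{proof}
If $B$ has CM by $M$, then $M$ is its own centralizer in $\End(H)$. So $J_B$ and its conjugates lie in $M\otimes\C$.

Conversely, suppose that the conjugates commute. They generate an algebra $M\otimes\C$, where $M$ is a commutative subalgebra of $\End(H)$. As $M$ commutes with $J_B$, it lies in the division algebra $\End(B)\otimes\Q$, so it is a field. Every $M$-subspace of $H$ comes from an abelian subvariety, because $J_B\in M\otimes\R$. Hence $\dim_MH=1$ and $B$ has CM by $M$.

Write $M=M_0(\delta)$, where $M_0$ is totally real and $\alpha=-\delta^2\in M_0$ is totally positive. Let $\alpha_j$ be the images of $\alpha$ under the real embeddings of $M_0$, and let $e_j\in M_0\otimes\R$ be the corresponding idempotents. Then
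\begin{equation}\label{eq:J}
J_B=\sum_j\beta_j^{-1}\delta e_j,\qquad\beta_j\in\R,\quad\beta_j^2=\alpha_j.
\end{equation}
If $\sigma e_j=e_{j'}$ then $\sigma\beta_j=\pm\beta_{j'}$. So $\sigma J_B$ is obtained from (\ref{eq:J}) by changing some signs. Thus the conjugates are real and finite in number.
\end{proof}

\begin{lemma}\label{le:fields}
The following holds:
\begin{itemize}
\item[1)] If an elliptic curve $E$ has CM by $\Q(\sqrt{-a})$, then $F(E)=\Q(\sqrt a)$.
\item[2)] The fields $F(B)$, where $B$ is a simple abelian surface with CM, are exactly the primitive quartic fields.
\end{itemize}
\end{lemma}
\begin{proof}
Statement 1) is immediate from (\ref{eq:J}). In dimension $2$ we first make a computation for any operator $J$ of the form (\ref{eq:J}). Suppose that $\alpha_1\alpha_2$ is not a square in $\Q$. Then $\alpha_1\neq\alpha_2$, so the four numbers $\pm\beta_1\pm\beta_2$ are distinct. Hence $\sigma$ fixes $J$ if and only if it fixes $u=\beta_1+\beta_2$, and the entries of $J$ generate $\Q(u)$. The element $u^2=\alpha_1+\alpha_2+2\beta_1\beta_2$ of the quadratic field $\Q(\beta_1\beta_2)$ is totally positive. Its norm $(\alpha_1-\alpha_2)^2$ is not a square in $\Q$. So $\Q(u)$ is primitive.

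Now let $B$ be a simple surface with CM. If $\beta_1\beta_2$ were rational, each $\sigma$ would change either both signs in (\ref{eq:J}) or none. Then all conjugates would be $\pm J_B$, whereas they generate an algebra of dimension $4$. So the computation applies and $F(B)$ is primitive.

Conversely, let $F=\Q(u)$ be primitive, with $u^2=\theta=x+y\sqrt a$ and $b=N(\theta)$. Let $u,u'$ be the positive square roots of $\theta,\theta'$, and put $\beta_{1,2}=(u\pm u')/2$. The numbers $\beta_{1,2}^2=(x\pm\sqrt b)/2$ are the two images of a totally positive element $\alpha\in M_0=\Q(\sqrt b)$. Their product $y^2a/4$ is not a square. Put $M=M_0(\sqrt{-\alpha})$ and give $M\otimes\R$ the complex structure (\ref{eq:J}). Its quotient $B$ by the ring of integers of $M$ is an abelian surface, since a complex torus defined by a CM type is algebraic. By the computation $F(B)=\Q(\beta_1+\beta_2)=F$. Hence all four choices of signs occur among the conjugates of $J_B$, and these span $M\otimes\C$. A rational subspace stable under $J_B$ is stable under the conjugates, and hence under $M$. So $B$ is simple.
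\end{proof}

\subsection{Families that measure degrees}\label{se:families}

Fix $n\geq2$. Let $V=\Q(i)^n$ carry the diagonal hermitian form $\langle1,\ldots,1,-1\rangle$. Let $W=\bigwedge V$ be the full exterior algebra of $V$ over $\Q(i)$, with the induced hermitian form $h$. Put $V_\C=V\otimes_{\Q(i)}\C$ and $W_\C=W\otimes_{\Q(i)}\C=W\otimes_\Q\R$. The group $\Gamma$ acts semilinearly on these spaces. For $X\in\End(V_\C)$ let $dX$ be its extension to a derivation of $W_\C$. The map $X\mapsto dX$ is a homomorphism of Lie algebras and commutes with $\Gamma$.

Let $\ell\subset V_\C$ be a negative line and $\pi$ the orthogonal projection onto $\ell$. Then
$$W_\C=\textstyle\bigwedge\ell^\perp\ \oplus\ \bigl(\ell\wedge\bigwedge\ell^\perp\bigr)$$
is an orthogonal sum, with $h$ positive definite on the first summand and negative definite on the second. The operator
\begin{equation}\label{eq:Jl}
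J_\ell=i(1-2\,d\pi)
\end{equation}
acts on the summands as $i$ and $-i$. It is a complex structure on $W\otimes_\Q\R$, and a multiple of the imaginary part of $h$ is a Riemann form for it. So
$$A_\ell=(W_\C,J_\ell)\big/\textstyle\bigwedge\Z[i]^n$$
is an abelian variety.

This construction is due to Satake \cite{Satake}. The operators $J_\ell$ form one orbit of the real unitary group of $V$. They define a Shimura subdatum of the Siegel datum of $W$, whose group is generated by $U(V)$ and the scalars $\Q(i)^*$. The image of a connected Shimura subdomain in a fine moduli space of polarized abelian varieties is a closed algebraic subvariety defined over $\Qb$ (see \cite{Deligne} and \cite[Section 3]{MO}). Restricting the universal family we obtain:

\medskip\noindent
$(*)$ \emph{There are a quasi-projective variety $S_n$ over $\Qb$ and a projective abelian scheme $\A\to S_n$ whose complex fibres are, up to isomorphism, exactly the varieties $A_\ell$.}

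\begin{definition}
Let $k\supseteq\Qb$ be an algebraically closed field and let $B_1,\ldots,B_r$ be simple abelian varieties over $k$. We write $R_n(B_1,\ldots,B_r)$ if there is $s\in S_n(k)$ such that $\Hom(B_j,\A_s)\neq0$ for all $j$.
\end{definition}

A simple variety $B$ over $k$ with CM comes from a variety over $\Qb$ which is unique up to isomorphism, so $F(B)$ is well defined. Fix elliptic curves $E_2,E_3$ with CM by $\Q(\sqrt{-2})$ and $\Q(\sqrt{-3})$.

\begin{prop}\label{pr:degree}
Let $B_1,\ldots,B_r$ be simple abelian varieties over $k$ with CM, and let $F=F(B_1)\cdots F(B_r)$. Then the following holds:
\begin{itemize}
\item[1)] If $[F:\Q]<n$, then $R_n(B_1,\ldots,B_r)$.
\item[2)] If $R_n(B_1,\ldots,B_r)$, then $[F:\Q]\leq n$.
\item[3)] If $B$ is any simple abelian variety over $k$ with $\dim B\leq2$ and $R_n(B,E_2,E_3)$, then $B$ has CM.
\end{itemize}
\end{prop}
\begin{proof}
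Homomorphisms of abelian varieties do not change under extensions of algebraically closed fields. In 2) and 3) all the data are defined over a countable algebraically closed subfield of $k$, which embeds into $\C$ over $\Qb$. In 1) we may take the $B_j$ over $\Qb$. A complex point $s$ and non-zero homomorphisms $B_j\to\A_s$ are then defined over a finitely generated $\Qb$-subalgebra of $\C$, and they specialize to a point of $S_n(\Qb)$ with non-zero homomorphisms. So we may assume that $k=\C$.

Let $B$ be simple and $H=H_1(B,\Q)$. A $\Q$-linear map $\varphi\colon H\to W$ extends to a $\C$-linear map $\varphi\colon H\otimes\C\to W_\C$, which commutes with $\Gamma$. The elements of $\Hom(B,A_\ell)\otimes\Q$ are those $\varphi$ for which $\varphi J_B=J_\ell\varphi$, or equivalently
\begin{equation}\label{eq:intertwine}
\varphi\circ\sigma J_B=\sigma J_\ell\circ\varphi\qquad\text{for all }\sigma\in\Gamma.
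\end{equation}
Since $B$ is simple, a non-zero such $\varphi$ is injective on $H\otimes\R$.

\medskip\noindent
{\it Proof of 1).} The field $F$ is totally real, of degree $D<n$. Choose $\lambda\in F$ which is negative, but whose images under all other embeddings of $F$ are positive. The form $\Tr_{F(i)/\Q(i)}(\lambda x\bar y)$ makes $F(i)$ a hermitian space of signature $(D-1,1)$. Hermitian spaces over $\Q(i)$ are classified by signature and by determinant modulo norms \cite{Jacobson}. As $D<n$, we can therefore identify $V$ with an orthogonal sum $F(i)\oplus V'$, where $V'$ is positive definite with a suitable determinant.

The algebra $F(i)\otimes_{\Q(i)}\C$ has an orthogonal basis of idempotents $e_\tau$, indexed by the embeddings $\tau\colon F\to\R$. The line $\ell=\C e_{\mathrm{id}}$ is negative. For $\sigma\in\Gamma$ the operator $\sigma\pi$ is the orthogonal projection onto $\C e_{\sigma|F}$. For a set $I$ of embeddings let $w_I$ be the exterior product of the $e_\tau$ with $\tau\in I$. By (\ref{eq:Jl}), $\sigma J_\ell$ multiplies $w_I$ by $-i$ if $\sigma|F\in I$, and by $i$ otherwise.

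Let $B=B_j$. The operators $\sigma J_B$ commute, have square $-1$, and depend only on $\sigma|F$. So there are a non-zero linear functional $\chi$ on $H\otimes\C$ and a set $I$ such that $\chi\circ\sigma J_B$ equals $-i\chi$ if $\sigma|F\in I$, and $i\chi$ otherwise. The $\C$-linear map $x\mapsto\chi(x)w_I$ satisfies (\ref{eq:intertwine}). The space of all $\C$-linear solutions of (\ref{eq:intertwine}) is $\Gamma$-stable, so it is defined over $\Q(i)$. Hence it contains a non-zero map taking $H$ into $W$, and $\Hom(B_j,A_\ell)\neq0$. The line $\ell$ does not depend on $j$, which proves 1).

\medskip
For 2) and 3) fix any negative line $\ell$. Let $\g\subseteq\End(V_\C)$ be the complex Lie algebra generated by the rank one idempotents $\sigma\pi$, $\sigma\in\Gamma$. We analyse it in the spirit of Zarhin's work on Hodge groups of K3 surfaces \cite{Zarhin}.

\medskip\noindent
{\it Claim. The $\g$-module $V_\C$ is completely reducible.}

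The unital associative algebra generated by the $\sigma\pi$ is $\Gamma$-stable, so it equals $\Lambda\otimes_{\Q(i)}\C$ for a subalgebra $\Lambda\subseteq\End(V)$. A subspace $U\subseteq V$ is a $\Lambda$-submodule if and only if $U_\C$ is $\pi$-stable. In this case $U_\C$ either contains $\ell$ or lies in $\ell^\perp$, so the form is non-degenerate on $U$. As $\pi$ is self-adjoint, $U^\perp$ is a complementary submodule. Thus $V$ is a semisimple $\Lambda$-module, and in characteristic zero this persists after extension of scalars. The claim follows.

\medskip
Decompose $V_\C$ into irreducible summands. Each $\sigma\pi$ has rank one, so it is non-zero on exactly one summand. Let $V_1,\ldots,V_m$ be the summands which arise in this way; clearly $m\leq n$. They are the submodules generated by the lines $\sigma\ell$, so $\Gamma$ permutes them transitively. We have $\g=\g_1\oplus\ldots\oplus\g_m$, where $\g_j$ is generated by the $\sigma\pi$ that are non-zero on $V_j$. The algebra $\g_j$ acts faithfully and irreducibly on $V_j$. Hence it is the sum of the semisimple (possibly zero) algebra $\s_j=[\g_j,\g_j]$ and a centre consisting of scalars \cite[19.1]{Humphreys}. In particular $\s_j$ contains all elements of $\g_j$ of trace zero, so
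\begin{equation}\label{eq:diff}
\sigma\pi,\ \sigma'\pi\in\g_j\ \Longrightarrow\ \sigma\pi-\sigma'\pi\in\s_j.
\end{equation}
Suppose that $\varphi\neq0$ satisfies (\ref{eq:intertwine}) for a simple $B$ and takes $H$ into $W$. Then $Y=\varphi(H\otimes\C)$ is stable under $\Gamma$ and under all $d(\sigma\pi)$. So we get a representation $\rho\colon\g\to\End(Y)$, $\rho(X)=dX|_Y$, which commutes with $\Gamma$.

\medskip\noindent
{\it Proof of 2).} If $B$ has CM, the operators $\sigma J_\ell$ commute on $Y$ by Lemma \ref{le:CM} and (\ref{eq:intertwine}). Hence $\rho(\s_j)=0$ for all $j$. Let $\sigma\pi$ and $\sigma'\pi$ lie in the same $\g_j$. By (\ref{eq:Jl}) and (\ref{eq:diff}), $\sigma J_\ell$ and $\sigma'J_\ell$ agree on $Y$, so $\varphi\circ(\sigma J_B-\sigma'J_B)=0$. The operator in brackets is real and $\varphi$ is injective on $H\otimes\R$. Therefore $\sigma J_B=\sigma'J_B$.

Apply this to $B_1,\ldots,B_r$. It follows that the elements of $\Gamma$ have at most $m$ different restrictions to $F$. Since $F$ is real, all its embeddings occur as such restrictions. So $[F:\Q]\leq m\leq n$.

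\medskip\noindent
{\it Proof of 3).} The last inequality, applied to $E_2$ and $E_3$, gives $m\geq4$. Take $\varphi$ and $\rho$ for the variety $B$. By transitivity the algebras $\rho(\s_j)$ are either all zero or all non-zero. In the second case their sum is direct and is a semisimple algebra of rank at least $4$. This is impossible, since it acts faithfully on a space $Y$ of dimension at most $4$. Hence $\rho(\g)$ is abelian.

By (\ref{eq:intertwine}), every commutator $C$ of two conjugates of $J_B$ satisfies $\varphi\circ C=0$. The complex conjugate of $C$ is again such a commutator. So $\varphi$ annihilates the real and the imaginary part of $C$, and both vanish because $\varphi$ is injective on $H\otimes\R$. By Lemma \ref{le:CM}, $B$ has CM.
\end{proof}

\section{Function fields of curves}

In this section $k$ is an algebraically closed field of characteristic zero, with a fixed embedding of $\Qb$, and $K=k(X)$ is the function field of a smooth projective curve $X$ over $k$.

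\begin{theorem}\label{th:main}
The structures $\G$ and $\Fin(\PP)$ are interpretable in $K$.
\end{theorem}

\subsection{Definability of homomorphisms}

The field $k$ is definable in $K$. Indeed, if $X$ has genus $g$, then the curve $y^2=x^{2g+3}-1$ has genus $g+1$ and admits no non-constant map from $X$. So the formula $\exists y\,(y^2=x^{2g+3}-1)$ defines $k$.

For a monic squarefree polynomial $f\in k[T]$ of degree $3$ or $5$, let $C_f$ be the smooth projective model of $y^2=f(T)$ and let $B_f=\Jac(C_f)$. We identify $f$ with its tuple of coefficients, and points of projective varieties with tuples of homogeneous coordinates.

Fix $t\in K$ with simple poles and with only simple critical points. A general linear projection of $X$ has these properties, and for $K=k(t)$ one can take $t$ itself. For $c\in k$ the function $f(t+c)$ has poles of odd order, so
$$K_{f,c}=K\bigl(\sqrt{f(t+c)}\bigr)$$
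is a quadratic extension of $K$.

\begin{lemma}\label{le:hom}
Let $A$ be an abelian variety over $k$. Then $\Hom(B_f,A)\neq0$ if and only if $A(K_{f,c})\neq A(K)$ for all $c\in k$.
\end{lemma}
\begin{proof}
A non-zero homomorphism gives a non-constant morphism $C_f\to A$. It does not factor through the projective line, so it is not invariant under the hyperelliptic involution. Substituting $T=t+c$ we get a point of $A(K_{f,c})\smallsetminus A(K)$.

Now suppose that $\Hom(B_f,A)=0$. If $K=k(t)$, then $K_{f,0}=k(C_f)$, all points of $A(K_{f,0})$ are constant, and we are done. In general we choose $c$ by specialization.

Regard $c$ as the coordinate on the affine line $\mathbf A^1$. Let $Z\to X\times\mathbf A^1$ be the double cover defined by $\sqrt{f(t+c)}$, with involution $\iota$. It is branched along the zeros of $f(t+c)$ and the poles of $t$, and these two divisors are disjoint. On each curve $X\times\{c\}$ the branch divisor has multiplicities at most $2$. So $Z\to\mathbf A^1$ is a proper flat family of connected curves with at most nodes. Let $\eta$ be the generic point of $\mathbf A^1$. Then $\Jac(Z_\eta)$ has semi-abelian reduction at every closed point of $\mathbf A^1$, so the inertia groups at these points act unipotently on its Tate modules \cite[Expos\'e IX]{SGA7}.

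The absolute Galois group of $k(c)$ acts on $\Hom(\Jac(Z_{\bar\eta}),A)$ through a finite quotient. The inertia groups above act on it unipotently, hence trivially (cf.\ \cite{Ribet}). Since $\mathbf A^1$ is simply connected, every $\psi\in\Hom(\Jac(Z_{\bar\eta}),A)$ is defined over $k(c)$.

A pole of $t$ gives a section of $Z\to\mathbf A^1$ fixed by $\iota$, which we use as the base point of the Abel--Jacobi map. Then $\psi$ gives a rational map $Z\dashrightarrow A$. The substitution $T=t+c$ identifies $Z$ birationally with $X\times C_f$, and $\iota$ with the hyperelliptic involution of the second factor. A rational map from a product of curves to an abelian variety is a sum of morphisms from the factors. The morphism from $C_f$ is constant by assumption. Therefore $\psi\iota_*=\psi$.

We now use the following theorem \cite{Noot,MP}. For an abelian scheme over an irreducible variety over an algebraically closed field $k$ of characteristic zero, there is a $k$-point of the base at which specialization of endomorphisms from the geometric generic fibre is bijective. Apply it to the product of $A$ and the relative Jacobian of $Z$, over the open set where $Z$ is smooth over $\mathbf A^1$. We obtain $c\in k$ such that $Z_c$ is smooth and $\psi\iota_*=\psi$ for all $\psi\in\Hom(\Jac(Z_c),A)$. Every morphism $Z_c\to A$ is a translate of the composition of the Abel--Jacobi map with such a $\psi$, so it is $\iota$-invariant. This means that $A(K_{f,c})=A(K)$.
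\end{proof}

\begin{cor}\label{co:hom}
Let $\A\to S$ be a projective abelian scheme over a quasi-projective $k$-variety. The set of pairs $(f,s)$ with $s\in S(k)$ and $\Hom(B_f,\A_s)\neq0$ is definable in $K$.
\end{cor}
\begin{proof}
Embed $\A$ into $S\times\mathbf P^N$. The condition $\A_s(K_{f,c})\neq\A_s(K)$ says that the equations of $\A_s$ have a non-zero solution $\bigl(u_j+v_j\sqrt{f(t+c)}\bigr)_{j}$, with $u_j,v_j\in K$, which is not proportional to its conjugate. This is a first-order condition on $f$, $s$, $c$ and $t$. Since $k$ is definable, Lemma \ref{le:hom} applies.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

By Proposition \ref{pr:hilbert} it is enough to interpret $\G$.

The surface $B_f$, for $f$ of degree $5$, is simple if and only if it has no non-zero homomorphism to an elliptic curve. This is definable by Corollary \ref{co:hom}, applied to the Legendre family. By $(*)$ and the same corollary, each relation $R_n(B_{f_1},\ldots,B_{f_r})$ is definable.

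Let $\mathcal E$ be the set of cubics $f$ for which $B_f$ has CM. Let $\mathcal S$ be the set of quintics $f$ for which $B_f$ is simple and has CM. By Lemma \ref{le:fields}, for $f\in\mathcal E\cup\mathcal S$ the field $F(B_f)F(E_2)F(E_3)$ has degree at most $16$. So, by parts 1) and 3) of Proposition \ref{pr:degree}, a simple $B_f$ has CM if and only if $R_{17}(B_f,E_2,E_3)$. Hence $\mathcal E$ and $\mathcal S$ are definable.

Write $F_f=F(B_f)$. By Lemma \ref{le:fields} there is a surjection $\mu\colon\mathcal E\to G$ with $F_f=\Q(\sqrt{\mu(f)})$. It will be the coordinate map of the interpretation. A simple abelian surface is isogenous to a principally polarized one, and the latter is the Jacobian of a curve of genus $2$. So the fields $F_f$ with $f\in\mathcal S$ are exactly the primitive quartic fields.

Each $F_f$ is a tower of quadratic extensions, so any compositum of these fields has degree a power of $2$. For $D\in\{2,4,8\}$ the number $D+1$ is not a power of $2$. Hence parts 1) and 2) of Proposition \ref{pr:degree} give
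\begin{equation}\label{eq:deg}
[F_{f_1}\cdots F_{f_r}:\Q]\leq D\ \Longleftrightarrow\ R_{D+1}(B_{f_1},\ldots,B_{f_r})
\end{equation}
for all $f_1,\ldots,f_r\in\mathcal E\cup\mathcal S$. Thus the left-hand side is definable. It remains to express the structure of $\G$ by conditions of this form.

\medskip\noindent
{\it Equality.} One has $a=1$ if and only if both $\Q(\sqrt a,\sqrt2)$ and $\Q(\sqrt a,\sqrt3)$ have degree at most $2$. For $a,b\neq1$ one has $a=b$ if and only if $[\Q(\sqrt a,\sqrt b):\Q]\leq2$.

\medskip\noindent
{\it Multiplication.} If $a=1$, $b=1$ or $a=b$, the product $ab$ is $b$, $a$ or $1$ respectively. Otherwise it is the unique $c\notin\{1,a,b\}$ with $[\Q(\sqrt a,\sqrt b,\sqrt c):\Q]\leq4$.

\medskip\noindent
{\it The relation $\perp$.} It holds if $a=1$ or $b=1$. For distinct $a,b\neq1$, Lemma \ref{le:dihedral} says that $a\perp b$ if and only if there are $f_1,f_2\in\mathcal S$ with
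$$[F_{f_1}(\sqrt a):\Q]\leq4,\qquad[F_{f_2}(\sqrt b):\Q]\leq4,\qquad[F_{f_1}F_{f_2}:\Q]\leq8.$$
Finally, let $a=b\neq1$. The subgroup $\{c\in G\mid a\perp c\}$ is infinite, because every odd prime that splits in $\Q(\sqrt a)$ divides some positive integer $x^2-a$ exactly once. Hence $a\perp a$ if and only if there is $c\notin\{1,a\}$ with $a\perp c$ and $a\perp ac$. Both conditions belong to the previous case.

\medskip
So the $\mu$-preimages of equality, multiplication and $\perp$ are definable in $K$. This completes the proof. \hfill$\Box$

\begin{cor}\label{co:main}
The field $K$ has $\mathrm{IP}_n$ for all $n$, $\mathrm{TP}_2$, and the strict order property. In particular, $\C(t)$ and $\Qb(t)$ are not NIP.
\end{cor}
\begin{proof}
Combine Theorem \ref{th:main} with Lemma \ref{le:fin}.
\end{proof}

\section{Arbitrary function fields}

By a \emph{function field} we mean a finitely generated transcendental extension of an arbitrary field. The cases not covered by Corollary \ref{co:main} are much easier, because Artin--Schreier or norm forms are available. We include them to obtain a complete statement.

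\begin{theorem}\label{th:all}
Every function field has $\mathrm{TP}_2$ and has $\mathrm{IP}_n$ for all $n$. In particular, no function field is NIP.
\end{theorem}
\begin{proof}
Enlarging the field of constants $k$, we may assume that the given field $K$ has transcendence degree one over $k$. A finite extension of $K$ is interpretable in $K$, so we may replace $k$ and $K$ by finite extensions.

\medskip\noindent
Case 1. The characteristic is positive. Functions with simple poles at different places give infinitely many Artin--Schreier extensions of $K$. But an $\mathrm{NTP}_2$ field has only finitely many such extensions \cite{CKS}, and an infinite $n$-dependent field has none \cite{Hempel}.

\medskip\noindent
Case 2. The characteristic is zero and $k(i)$ is algebraically closed. Apply Corollary \ref{co:main} to $K(i)$.

\medskip\noindent
Case 3. The characteristic is zero and $k(i)$ is not algebraically closed. By Galois theory and Kummer theory, after a finite extension we may assume that $k$ contains $i$, the $r$-th roots of unity for some prime $r$, and an element $a\notin k^r$. Then $T^{r^m}-a$ is irreducible over $k$ for all $m$ \cite[VI, Theorem 9.1]{Lang}. So every finite extension of $k$, and in particular the residue field of every place of $K/k$, contains an element which is not an $r$-th power.

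For $x\in K^*\smallsetminus K^{*r}$ let $\mathcal N(x)\leq K^*$ be the group of norms from $K(x^{1/r})$. These groups are uniformly definable. If $v(x)=1$ at a place $v$, then the extension is totally ramified at $v$. So a $v$-unit in $\mathcal N(x)$ has an $r$-th power as its residue.

Suppose we are given finitely many elements $x_\nu$ and distinct places $v_{\nu j}$, $j\in[N]$, such that
\begin{equation}\label{eq:places}
v_{\nu j}(x_\nu)=1,\qquad v_{\nu j}(x_{\nu'}-1)>0\quad\text{for }\nu'\neq\nu.
\end{equation}
The places $v_{\nu1},\ldots,v_{\nu N}$ split completely in $L_\nu=K(x_{\nu'}^{1/r}\mid\nu'\neq\nu)$. By weak approximation in $L_\nu$, there is a norm $y_{\nu j}$ from $L_\nu$ which is a unit at these places, whose residue at $v_{\nu j}$ is not an $r$-th power, and whose residue at the others is $1$. Then
$$y_{\nu j}\in\mathcal N(x_{\nu'})\ \ (\nu'\neq\nu),\qquad y_{\nu j}\notin\mathcal N(x_\nu),\qquad y_{\nu j}/y_{\nu j'}\notin\mathcal N(x_\nu)\ \ (j'\neq j).$$

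For $\mathrm{TP}_2$ let $\nu$ run over $[N]$, and choose the $x_\nu$ by weak approximation. For each $\nu$ the cosets $y_{\nu j}\mathcal N(x_\nu)$ are pairwise disjoint. For each function $f$ the product $\prod_\nu y_{\nu,f(\nu)}$ lies in all the cosets $y_{\nu,f(\nu)}\mathcal N(x_\nu)$.

For $\mathrm{IP}_n$ let $\nu$ run over $[N]^n$, and use one place $v_\nu$ for each $\nu$. Choose $b_{m,i}\in K$, for $m\in[n]$ and $i\in[N]$, as follows. If $\nu_m\neq i$, then $v_\nu(b_{m,i})>0$. If $\nu_m=i$, then $v_\nu(b_{m,i}-1)$ equals $1$ for $m=1$ and is at least $2$ for $m>1$. The elements $x_\nu=1-b_{1,\nu_1}\cdots b_{n,\nu_n}$ satisfy (\ref{eq:places}), so we obtain elements $y_\nu$ as above. For $I\subseteq[N]^n$ the product $a_I=\prod_{\nu\notin I}y_\nu$ lies in $\mathcal N(1-b_{1,\nu_1}\cdots b_{n,\nu_n})$ if and only if $\nu\in I$.
\end{proof}

\section{Open problems}

The decidability of the theory of $\C(t)$ remains open. By \cite[Section 3]{KMS}, the finite binary predicates over an infinite set suffice to interpret arithmetic. So a positive answer to the following question would imply undecidability.

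\begin{problem}
Are the finite subsets of $\PP\times\PP$ uniformly definable in $\C(t)$, for the interpretation of $\PP$ constructed above?
\end{problem}

We have used Proposition \ref{pr:degree} only for fields of degree at most $4$ and their composita. It holds in all degrees, which suggests the next question.

\begin{problem}
Consider the set of totally real number fields, with a predicate for each degree and with the operation of compositum defined degree by degree. Is its many-sorted first-order theory interpretable in $\C(t)$? Is it decidable?
\end{problem}

\end{document}
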